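\documentclass[12pt]{article}
\title{A non-amenable cubic automaton group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\maketitle

\begin{abstract}
  Over every alphabet with at least two letters we construct a non-amenable automaton group of cubic activity.
  This answers a question of Sidki in the negative.
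  Since Amir, Angel and Vir\'ag showed that quadratic activity implies amenability, the degree is the smallest possible.
  The proof pushes an almost invariant function down the tree, one level at a time.
  The same method gives a cubic automaton group without the Haagerup property, and a non-amenable contracting group.
\end{abstract}

\section{Introduction}

Groups generated by finite automata have long served as test cases for amenability.
Some, such as the Grigorchuk and Basilica groups, are amenable for non-elementary reasons, while others are free.
To define them, let $X$ be an alphabet of $m$ letters, and identify the rooted $m$-ary tree $T_m$ with the set of finite words over $X$.
For $g\in\Aut(T_m)$ and a word $v$, the \textbf{section} $g_v\in\Aut(T_m)$ is given by $g(vw)=g(v)g_v(w)$.
(Our groups act on the left.)
An \textbf{automaton group} is a group generated by a finite subset of $\Aut(T_m)$ which is closed under taking sections; see \cite{Nek05}.

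Following Sidki \cite{Sidki00}, the \textbf{activity} $a_n(g)$ counts the words $v$ of length $n$ with $g_v\ne1$.
An automaton group has \textbf{degree $d$} if $a_n(g)=O(n^d)$ for its generators, and hence for all its elements.
Sidki \cite{Sidki04} proved that such groups contain no non-abelian free subgroup, and raised the following problem.

\begin{question}\label{Q:sidki}
  Must an automaton group of finite degree be amenable?
\end{question}

The answer is yes for degree $0$ by Bartholdi, Kaimanovich and Nekrashevych \cite{BKN}, and for degrees $1$ and $2$ by Amir, Angel and Vir\'ag \cite{AAV1,AAV2}.
We show that it is no in every remaining degree.

\begin{thm}\label{T:main}
  For every $m\ge2$ there is a non-amenable automaton group of degree $3$ acting on $T_m$.
\end{thm}

Together with the theorem of \cite{AAV2} that automaton groups of degree $2$ are amenable, this settles Question~\ref{Q:sidki} for each degree and each alphabet.

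\begin{corollary}
  Let $m\ge2$ and $d\ge0$. The automaton groups of degree $d$ acting on $T_m$ are all amenable if and only if $d\le2$.
\end{corollary}

The positive results were obtained by two methods.
The first goes back to Bartholdi and Vir\'ag \cite{BV}, and is used in \cite{BKN,AAV1}.
One embeds the group in a \textbf{mother group}, and shows that a suitable random walk there has zero entropy by following its sections down the tree.
The second is due to Juschenko, Nekrashevych and de la Salle \cite{JNS}, and derives amenability from recurrence of Schreier graphs.
The resistance bounds of \cite{AAV2} supply this recurrence in degree $2$.

Both methods were known to stop there.
Amir and Vir\'ag \cite{AV} showed that mother groups of degree $d\ge3$ have transient Schreier graphs and are not Liouville, except possibly when $d=3$ and $m=2$.
These two properties do not rule out amenability: the lamplighter group over $\Z^3$, acting on $\Z^3$, has both.
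Moreover, polynomial activity groups which are contracting are amenable in every degree \cite{NPT,MBNZ}.

Our argument also proceeds by following sections down the tree, but it tracks an almost invariant function on the group instead of a random walk.
The closest precedent we know is the construction by Rozenman, Shalev and Wigderson \cite{RSW} of Cayley expanders in iterated wreath products, where a spectral gap is carried from one level to the next with the help of commutators.
In our setting the level Schreier graphs are not expanders, and an improvement appears only after many levels.
The idea of deriving smaller almost invariant functions from a given one appears in Moore's work on Thompson's group \cite{Moore}.

\subsection{A family of cubic groups}\label{sec:def}

For a word $v$ and an automorphism $g$, let $v*g$ be the automorphism which maps $vw$ to $v\,g(w)$ and fixes all words not beginning with $v$.
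A permutation of $X$ is viewed as the automorphism which acts on the first letter only.

Set $r=2^{28}$, and let $X$ have $8r=2^{31}$ letters.
We fix a set $Y\subset X$ of size $r$, a letter $0\in Y$, and fifteen distinct letters $1,\dots,7,\bar0,\bar1,\dots,\bar7$ outside $Y$.
A pair of groups $H\le A\le\Sym(X)$ is called \textbf{admissible} if the following hold.
\begin{enumerate}[label=(A\arabic*),nosep]
\item $A$ is transitive, and each element of $H$ is a product of two commutators of elements of $A$.
\item The elements of $H$ which preserve $Y$ act transitively on $Y$.
\item For $1\le i\le7$ there is a $\sigma_i\in H$ which fixes $0$ and exchanges $i$ with $\bar i$, and a $\tau_i\in H$ which exchanges $0$ with $i$ and $\bar0$ with $\bar i$.
\end{enumerate}
For example, $H=A=\Alt(X)$ is admissible, since every element of this group is a commutator \cite{Ore}.
In Section~\ref{sec:groups} we give a second example, adapted to the binary tree.

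For $1\le i\le7$ and an automorphism $g$, let $\rho_i(g)$ act as $g$ on the subtree at $0^ni$ for every $n\ge0$, and trivially elsewhere.
Then $\rho_i$ is an injective homomorphism, and
\begin{equation}\label{eq:rho}
  \rho_i(g)=\big(0*\rho_i(g)\big)\,(i*g).
\end{equation}
Given an admissible pair, let $G$ be the group generated by the following nine copies of $A$:
\begin{gather*}
  A_0=A,\qquad A_1=\rho_1(A_0),\qquad A_2=\rho_1(A_1),\\
  B_j=\rho_{2+j}(A_j),\qquad C_j=\rho_{5+j}(B_j)\qquad(j=0,1,2).
\end{gather*}
Generators of this kind are those of Neumann's groups \cite{Neumann} and of the mother groups in \cite{AAV1}.
By \eqref{eq:rho}, the union of the nine groups is closed under sections.
Since $a_n(\rho_i(g))\le1+\sum_{k<n}a_k(g)$, the elements of $A_j$, $B_j$ and $C_j$ have activity $O(n)$, $O(n^2)$ and $O(n^3)$ respectively.
Thus $G$ is an automaton group of degree $3$.

\subsection{Results for the cubic groups}

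If a finite group $F$ acts unitarily on a complex Hilbert space, we write $P_F=|F|^{-1}\sum_{g\in F}g$ for the orthogonal projection onto the invariant vectors.
The \textbf{energy} of a vector $f$ with respect to $F$ is
\begin{equation}\label{eq:energy}
  \cE_F(f)=\|f-P_Ff\|^2=\frac1{2|F|}\sum_{g\in F}\|f-gf\|^2 .
\end{equation}
For a vector in a unitary representation of $G$, put
\[
  \alpha(f)=\sum_{j=0}^2\cE_{A_j}(f),\qquad
  \beta(f)=\sum_{j=0}^2\cE_{B_j}(f),\qquad
  \gamma(f)=\sum_{j=0}^2\cE_{C_j}(f).
\]
Theorem~\ref{T:main} follows from a spectral gap for the left regular representation.
We have not tried to optimize the constants.

\begin{thm}\label{T:gap}
  For any admissible pair and any finitely supported $f\in\ell^2(G)$,
  \[
    \alpha(f)+\beta(f)+\gamma(f)\ge2^{-1050}\|f\|^2 .
  \]
  In particular, $G$ is not amenable.
\end{thm}

For alternating groups the proof works in every unitary representation.
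Recall that a pair $(G,\Lambda)$ with $\Lambda\le G$ has \textbf{relative property (T)} if every unitary representation of $G$ with almost invariant vectors has a non-zero $\Lambda$-invariant vector.

\begin{thm}\label{T:relT}
  Let $H=A=\Alt(X)$ and $y\in Y\setminus\{0\}$.
  Then $G$ contains the infinite group $\Lambda=\bigoplus_{t\ge0}(0^ty*A)$, and $(G,\Lambda)$ has relative property (T).
  In particular, $G$ does not have the Haagerup property.
\end{thm}

An automaton group is \textbf{contracting} if it has a finite subset which contains all sufficiently deep sections of each element.
Whether all contracting groups are amenable is another well known question.
Matte Bon, Nekrashevych and Zheng \cite{MBNZ} proved amenability when the limit space has conformal dimension less than $2$, and gave a contracting group which is not Liouville.
A short variant of our argument, which uses Kassabov's expanders \cite{Kassabov}, answers this question as well.

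\begin{thm}\label{T:contracting}
  There is a non-amenable contracting automaton group.
\end{thm}

\paragraph{Structure of the paper.}
Section~\ref{sec:groups} describes the binary admissible pair and some large finite subgroups of $G$.
Section~\ref{sec:energy} contains general inequalities for energies of finite groups, which make no reference to trees.
In Section~\ref{sec:descent} we use these to push functions down the tree, and prove Theorems~\ref{T:gap} and~\ref{T:main}.
Theorems~\ref{T:relT} and~\ref{T:contracting} are proved in Section~\ref{sec:variations}.

\section{Combinatorial description of the groups}\label{sec:groups}

\begin{lemma}\label{L:binary}
  Identify $X$ with the leaves of the binary tree of depth $31$, and let $A$ be the automorphism group of this finite tree.
  Then $Y$, the special letters and $H$ can be chosen so that $H\le A$ is admissible.
\end{lemma}

\begin{proof}
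  Write $X=\Z_2\times Z\times\Z_2$ with $Z=\Z_2^{29}$, the coordinates being read from the root.
  Let $H\le A$ consist of the maps
  \[
    (p,z,q)\mapsto(p,\ z+t,\ q+\phi(z)),\qquad t\in Z,\quad \phi:Z\to\Z_2 .
  \]
  Each of them is the product of one with $t=0$ and one with $\phi=0$.
  A map $h$ of either kind has $h^2=1$.
  It is therefore the commutator of the flip of $p$ with the element of $A$ which acts as $h$ when $p=0$ and trivially when $p=1$.
  This gives (A1).

  Let $Y=\{0\}\times Z_0\times\{0\}$, where $Z_0\le Z$ has index $2$, and let the letter $0$ be $(0,0,0)$.
  Translations by $Z_0$ give (A2).
  Take distinct $z_1,\dots,z_7\in Z\setminus Z_0$, let the letter $i$ be $(0,z_i,0)$, and let the bar flip the last coordinate.
  For (A3), take $\tau_i$ to be the translation by $z_i$, and take $\sigma_i$ with $t=0$ and $\phi$ the indicator of $z_i$.
\end{proof}

From now on we work with an arbitrary admissible pair.
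For $k\ge1$ let $W_k$ be the finite group generated by the groups $v*H$ with $|v|<k$.
Thus $W_1=H$, the groups $W_k$ strictly increase, and $x*W_k\le W_{k+1}$ for every letter $x$.
The next lemma is a quantitative form of the usual commutator argument for branch groups.
What matters is that the base of the exponent is small compared with $|X|$.

\begin{lemma}\label{L:words}
  If $h\in H$ and $|v|=n$, then $v*h$ is a product of at most $8\cdot3^n$ elements of $A_0\cup A_1$.
  Consequently $W_k\le\langle A_0,A_1\rangle$ and $\rho_1(W_k)\le\langle A_1,A_2\rangle$ for all $k$, and $\langle A_0,A_1\rangle$ is infinite.
\end{lemma}

\begin{proof}
  We measure length with respect to $S=A_0\cup A_1$. For $a\in A$,
  \[
    \rho_1(a)=(0*\rho_1(a))(1*a),\qquad \tau_1\rho_1(a)\tau_1^{-1}=(0*a)(1*\rho_1(a)).
  \]
  So for every $s\in S$, some $A$-conjugate of an element of $A_1$ has the form $(0*s)(1*s')$.
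  Given a letter $x$, choose $p\in A$ with $p(0)=x$.
  Conjugating further by $p$ or by $p\sigma_1$, we see that $(x*s)(p(1)*s')$ and $(x*s)(p(\bar1)*s')$ have length at most $3$.

  Suppose $g,g'$ have length at most $\ell$.
  Multiplying the elements just found gives elements $(x*g)(p(1)*u)$ and $(x*g')(p(\bar1)*u')$ of length at most $3\ell$, for some $u,u'$.
  The letters $x,p(1),p(\bar1)$ are distinct, so the commutator of these two elements is $x*[g,g']$.
  By induction on $n$, for $a,a'\in A$ the element $v*[a,a']$ is a commutator of two elements of length at most $3^n$.
  The bound follows from (A1), and the statement about $\rho_1(W_k)$ follows since $\rho_1$ is a homomorphism.
\end{proof}

Let $G\wr A$ be the group generated by $A$ and the groups $x*G$ for $x\in X$.
It contains $G$, and it acts on $G^X$ by
\begin{equation}\label{eq:action}
  (g\omega)_{g(x)}=g_x\,\omega_x .
\end{equation}
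In this action $A$ permutes the coordinates, and $x*g$ multiplies coordinate $x$ on the left by $g$.

\section{Energy inequalities}\label{sec:energy}

All projections below are orthogonal.
We will often use the following three elementary facts.
\begin{enumerate}[label=(E\arabic*),nosep]
\item $\sqrt{\cE_F}$ is a seminorm, bounded by the norm and increasing in $F$. For $g\in F$ we have $\|f-gf\|\le2\sqrt{\cE_F(f)}$.
\item If a projection $R$ commutes with $P_F$, then $\cE_F(f)=\cE_F(Rf)+\cE_F(f-Rf)$. This applies to $R=P_{F'}$ when one of $F,F'$ normalizes the other.
\item If $R_1,\dots,R_n$ are commuting projections, then
  \[\|f-R_1\cdots R_nf\|^2\le\sum_i\|f-R_if\|^2.\]
\end{enumerate}

For a map $p:\Omega\to\Omega'$ of countable sets and $f\in\ell^2(\Omega)$, define the \textbf{marginal} $p_*f\in\ell^2(\Omega')$ by
\[
  p_*f(\omega')=\Big(\sum_{p(\omega)=\omega'}|f(\omega)|^2\Big)^{1/2}.
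\]
It has the same norm as $f$.
The first lemma is the familiar fact that marginals contract the Hellinger distance.

\begin{lemma}\label{L:marginal}
  Let finite groups $F$ and $F'$ act on $\Omega$ and $\Omega'$.
  Suppose $\theta:F\to F'$ is a surjective homomorphism with $p(g\omega)=\theta(g)p(\omega)$ for all $g,\omega$.
  Then $\cE_{F'}(p_*f)\le\cE_F(f)$.
\end{lemma}

\begin{proof}
  We have $p_*(gf)=\theta(g)p_*f$.
  The triangle inequality in each fibre gives $\|p_*f-p_*(gf)\|\le\|f-gf\|$.
  Now square and average over $g$.
\end{proof}

The second lemma plays the role of the parallel law for electrical networks.

\begin{lemma}\label{L:parallel}
  Let $(P_y)_{y\in Y}$ be commuting projections, and put $J_y=(1-P_y)\prod_{y'\ne y}P_{y'}$. Then
  \[
    \sum_{y\in Y}\|J_yf\|^2\le\Big\|f-\prod_{y\in Y}P_y\,f\Big\|^2 .
  \]
\end{lemma}

\begin{proof}
  The $J_y$ and $\prod_yP_y$ are projections with mutually orthogonal ranges.
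\end{proof}

By \eqref{eq:rho}, a generator $\rho_i(g)$ acts in two subtrees at once.
We would like its energy to bound the sum of the energies of the two parts, but in general they can cancel.
The next proposition is a substitute, valid for vectors with one extra symmetry.
It will be applied repeatedly, so it is essential that the first term on the right has coefficient $1$.

\begin{prop}\label{P:split}
  Let $F$ be a finite group, and let $F^3$ act unitarily on a Hilbert space.
  Let $\sigma$ be a unitary operator with $\sigma(g_0,g_1,g_2)\sigma^{-1}=(g_0,g_2,g_1)$.
  Consider the subgroups
  \[
    \Delta=\{(g,g,1):g\in F\},\qquad D=\{(1,g,g'):gg'\in[F,F]\}.
  \]
  If $\sigma f=f$, then
  \[
    \cE_\Delta(f)\ge\cE_\Delta(P_Df)+\tfrac18\,\cE_D(f).
  \]
\end{prop}

\begin{proof}
  The group $D$ is normal in $F^3$ and is preserved by exchanging the last two coordinates.
  Hence $P_D$ commutes with $F^3$ and with $\sigma$.
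  Let $\xi=f-P_Df$, so that $\sigma\xi=\xi$.
  By (E2) it suffices to show that $8\cE_\Delta(\xi)\ge\|\xi\|^2$.

  Consider $T=|F|^{-1}\sum_g(1,g^{-1},g)$ on an irreducible representation $\pi\otimes\pi'$ of $1\times F\times F$.
  By the Schur orthogonality relations, $T=0$ if $\pi\not\cong\pi'$, while if $\pi=\pi'$ then $T$ is the flip of the two tensor factors divided by $\dim\pi$.
  If $\pi=\pi'$ has dimension one, then $D$ acts trivially.
  Therefore $T$ has norm at most $1/2$ on the range of $1-P_D$, and
  \[
    \frac1{|F|}\sum_g\|(g,g,1)\xi-(g,1,g)\xi\|^2=2\|\xi\|^2-2\operatorname{Re}\langle\xi,T\xi\rangle\ge\|\xi\|^2 .
  \]
  On the other hand, since $\sigma\xi=\xi$, the elements $(g,g,1)$ and $(g,1,g)$ move $\xi$ by the same distance.
  So the left side is at most $4|F|^{-1}\sum_g\|\xi-(g,g,1)\xi\|^2=8\cE_\Delta(\xi)$.
\end{proof}

Finally, we record how errors accumulate.

\begin{lemma}\label{L:sum}
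  If $u_t,y_t,z_t\ge0$ and $u_{t+1}+y_t\le(\sqrt{u_t}+z_t)^2$ for $0\le t<n$, then
  $\sum_{t<n}y_t\le\big(\sqrt{u_0}+\sum_{t<n}z_t\big)^2$.
\end{lemma}

\begin{proof}
  The numbers $v_t=u_t+\sum_{s<t}y_s$ satisfy $v_{t+1}\le v_t+2\sqrt{u_t}\,z_t+z_t^2\le(\sqrt{v_t}+z_t)^2$.
\end{proof}

\section{Descent in $G$}\label{sec:descent}

We first bound the energies of the large finite subgroups of $G$ in terms of the generators.

\begin{lemma}\label{L:W}
  For $k\ge1$ and any vector $f$ in a unitary representation of $G$, both $\cE_{W_k}(f)$ and $\cE_{\rho_1(W_k)}(f)$ are at most $(72r)^k\alpha(f)$.
\end{lemma}

\begin{proof}
  If $|v|=n$ and $h\in H$, then Lemma~\ref{L:words} and (E1) give $\|f-(v*h)f\|\le16\cdot3^n\sqrt{\alpha(f)}$.
  By \eqref{eq:energy}, $\cE_{v*H}(f)\le128\cdot9^n\alpha(f)$.
  Let $U_n$ be the direct product of the $(8r)^n$ groups $v*H$ with $|v|=n$.
  It is normalized by $U_{n'}$ for $n'<n$.
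  Hence the projections $P_{U_n}$ commute, and their product over $n<k$ is $P_{W_k}$.
  Using (E3) twice,
  \[
    \cE_{W_k}(f)\le\sum_{n<k}\cE_{U_n}(f)\le128\sum_{n<k}(72r)^n\alpha(f)\le(72r)^k\alpha(f).
  \]
  The same proof applies to the images of all these groups under $\rho_1$, with $A_1\cup A_2$ in place of $A_0\cup A_1$.
\end{proof}

We now describe one step down the tree.
It depends on an integer $L\ge2$.
Put
\[
  F_1=W_L,\qquad F_{2+j}=A_j,\qquad F_{5+j}=B_j\qquad(j=0,1,2),
\]
and write $\widehat F_i=\rho_i(F_i)$.
Thus $\widehat F_1=\rho_1(W_L)$, $\widehat F_{2+j}=B_j$ and $\widehat F_{5+j}=C_j$.
All of these are finite subgroups of $G$.

\begin{lemma}\label{L:step}
  For every $f\in\ell^2(G)$ there are $f^+\in\ell^2(G)$ and $q_1,\dots,q_7\ge0$ with the following properties.
  \begin{enumerate}[label=\textup{(\alph*)}]
  \item $\cE_{\widehat F_i}(f^+)+q_i/8\le\Big(\sqrt{\cE_{\widehat F_i}(f)}+\sqrt{\cE_H(f)}\Big)^2$ for $1\le i\le7$.
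  \item $\cE_{F_i}(f^+)\le q_i$ for $1\le i\le7$.
  \item $\cE_{W_k}(f^+)\le r^{-1}\cE_{W_{k+1}}(f)$ for $1\le k<L$.
  \item $0\le\|f\|^2-\|f^+\|^2\le\cE_{W_L}(f)+\sum_iq_i$.
  \item Every element of $\supp f^+$ is a section of an element of $\supp f$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  We work in $\ell^2(G^X)$, with the action \eqref{eq:action} of $G\wr A$.
  Let $\varphi$ be the marginal of $f$ under the $G$-equivariant map $g\mapsto g(1,\dots,1)$, and let $\psi=P_H\varphi$.
  By Lemma~\ref{L:marginal}, $\cE_F(\varphi)\le\cE_F(f)$ for every finite $F\le G$.
  In particular $\|\varphi-\psi\|^2\le\cE_H(f)$.
  From (E1) and (E2) respectively we get
  \begin{equation}\label{eq:psi}
    \sqrt{\cE_{\widehat F_i}(\psi)}\le\sqrt{\cE_{\widehat F_i}(f)}+\sqrt{\cE_H(f)},
    \qquad \cE_{W_k}(\psi)\le\cE_{W_k}(f).
  \end{equation}

  Define
  \[
    D_i=\big\{(i*g)(\bar i*g'):\ g,g'\in F_i,\ gg'\in[F_i,F_i]\big\},\qquad q_i=\cE_{D_i}(\psi),
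  \]
  and
  \[
    \Pi=\prod_{y\in Y\setminus\{0\}}P_{y*W_{L-1}},\qquad R=\Pi P_{D_1}\cdots P_{D_7},\qquad \chi=R\psi .
  \]
  The eight factors of $R$ act in disjoint sets of coordinates, so they commute.
  None of them acts in coordinate $0$ or $\bar0$.
  Let $f^+$ be the marginal of $\chi$ under $\omega\mapsto\omega_0$.

  (a) Let $(g_0,g_1,g_2)\in F_i^3$ act as $(0*\rho_i(g_0))(i*g_1)(\bar i*g_2)$, and take $\sigma=\sigma_i$, which fixes $\psi$.
  In the notation of Proposition~\ref{P:split} we have $D=D_i$, and $\Delta=\widehat F_i$ by \eqref{eq:rho}. Hence
  \[
    \cE_{\widehat F_i}(P_{D_i}\psi)+q_i/8\le\cE_{\widehat F_i}(\psi).
  \]
  The group $\widehat F_i$ acts only in coordinates $0$ and $i$, so it commutes with the other seven factors of $R$.
  By (E2), $\cE_{\widehat F_i}(\chi)\le\cE_{\widehat F_i}(P_{D_i}\psi)$.
  Since $(\rho_i(g)\omega)_0=\rho_i(g)\omega_0$, Lemma~\ref{L:marginal} gives $\cE_{\widehat F_i}(f^+)\le\cE_{\widehat F_i}(\chi)$.
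  Now use \eqref{eq:psi}.

  (b) The group $D_i'=\tau_iD_i\tau_i^{-1}$ acts only in coordinates $0$ and $\bar0$, so it commutes with $R$.
  Taking the section at $0$ maps $D_i'$ onto $F_i$.
  By Lemma~\ref{L:marginal}, (E2) and $\tau_i\psi=\psi$,
  \[
    \cE_{F_i}(f^+)\le\cE_{D_i'}(\chi)\le\cE_{D_i'}(\psi)=q_i .
  \]

  (c) Apply Lemma~\ref{L:parallel} to $\psi$, with $P_y=P_{y*W_k}$.
  If $h\in H$ preserves $Y$ then $hJ_yh^{-1}=J_{h(y)}$, so by (A2) the $r$ norms $\|J_y\psi\|$ are equal.
  The groups $y*W_k$ all lie in $W_{k+1}$, and therefore
  \[
    r\|J_0\psi\|^2\le\cE_{W_{k+1}}(\psi)\le\cE_{W_{k+1}}(f).
  \]
  Since $W_k\le W_{L-1}$, we have $RP_y=R$ for $y\in Y\setminus\{0\}$, and so $(1-P_0)\chi=RJ_0\psi$.
  By Lemma~\ref{L:marginal}, $\cE_{W_k}(f^+)\le\|(1-P_0)\chi\|^2\le\|J_0\psi\|^2$.

  (d) We have $\|f\|=\|\varphi\|\ge\|\psi\|\ge\|\chi\|=\|f^+\|$. By (E3),
  \[
    \|\psi\|^2-\|\chi\|^2\le\|\psi-\Pi\psi\|^2+\sum_iq_i\le\cE_{W_L}(\psi)+\sum_iq_i .
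  \]
  Since $P_{W_L}\psi=P_{W_L}\varphi$, we also have
  $\|\varphi\|^2-\|\psi\|^2+\cE_{W_L}(\psi)=\cE_{W_L}(\varphi)\le\cE_{W_L}(f)$.

  (e) Every coordinate of a point in $\supp\varphi$ is a section of an element of $\supp f$.
  The same holds for $\psi$, because $H$ only permutes coordinates.
  The groups averaged over in $R$ leave coordinate $0$ unchanged.
\end{proof}

The next lemma is the heart of the proof.
We run $N$ steps with the same $L$, starting from a function with $\alpha(f)$ of order $N^{-5/4}$.
This is small enough to keep the errors in (a) under control for all $N$ steps.
The cubic generators then force $\beta$ to be $O(1/N)$ on average, and in turn the quadratic generators force $\alpha$ to be $O(N^{-3/2})$ at some step.
At that step we can start again with larger $L$ and $N$.
To keep track of the norm we use
\[
  \Phi(f)=\|f\|^2-8\beta(f)-8\gamma(f).
\]

\begin{lemma}\label{L:phase}
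  Let $L\ge19$, and suppose $\|f_0\|\le1$ and $\alpha(f_0)\le2^{-35L}$.
  Define $f_{t+1}=f_t^+$, using the parameter $L$.
  Then there is an $n\ge1$ such that
  \begin{gather*}
    \alpha(f_n)\le2^{-35(L+1)},\qquad \Phi(f_n)\ge\Phi(f_0)-209\,(3/4)^L,\\
    \sum_{t<n}\sqrt{\cE_H(f_t)}\le(3/4)^L .
  \end{gather*}
\end{lemma}

\begin{proof}
  The labels (a)--(d) refer to Lemma~\ref{L:step}, and $q_{i,t}$ denotes $q_i$ for the step from $f_t$ to $f_{t+1}$.
  By (d) we have $\|f_t\|\le1$, so every energy $\cE_F(f_t)$ is at most $1$.
  Set
  \[
    N=r^{L-2},\qquad \varepsilon=(72r)^L2^{-35L}=(9/16)^L,\qquad e_t=\cE_H(f_t),
  \]
  and
  \[
    \Sigma=\sum_{t<N}e_t,\qquad \delta=\sum_{t<N}\sqrt{e_t},\qquad Q=\sum_{t<N}q_{1,t}.
  \]
  By Cauchy--Schwarz, $\delta^2\le N\Sigma$.

  \medskip\noindent\emph{The errors.}
  Lemma~\ref{L:W} gives $\cE_{\widehat F_1}(f_0)\le\varepsilon$.
  By (a) and Lemma~\ref{L:sum},
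  \begin{equation}\label{eq:Q}
    Q\le8(\sqrt\varepsilon+\delta)^2\le16\varepsilon+16N\Sigma .
  \end{equation}
  Recall that $H=W_1$.
  For $t<L$, repeated use of (c), followed by Lemma~\ref{L:W}, gives
  \[
    e_t\le r^{-t}\cE_{W_{t+1}}(f_0)\le r\,72^{t+1}2^{-35L}.
  \]
  The sum of these terms is at most $2r^{1-L}\varepsilon$.
  For $t\ge L$, repeated use of (c), followed by (b) with $i=1$, gives
  \[
    e_t\le r^{1-L}\cE_{W_L}(f_{t-L+1})\le r^{1-L}q_{1,t-L}.
  \]
  Thus $\Sigma\le r^{1-L}(2\varepsilon+Q)$.
  With \eqref{eq:Q} this yields $rN\Sigma\le18\varepsilon+16N\Sigma$.
  Since $r\ge34$, we conclude that
  \begin{equation}\label{eq:errors}
    N\Sigma\le\varepsilon,\qquad \delta\le\sqrt\varepsilon=(3/4)^L,\qquad Q\le32\varepsilon .
  \end{equation}
  This proves the third assertion for every $n\le N$.

  \medskip\noindent\emph{The norm.}
  As all energies are at most $1$, (a) implies
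  \[
    q_{i,t}\le8\big(\cE_{\widehat F_i}(f_t)-\cE_{\widehat F_i}(f_{t+1})\big)+24\sqrt{e_t}.
  \]
  Substituting this in (d) for $i=2,\dots,7$ gives
  \[
    \Phi(f_t)-\Phi(f_{t+1})\le\cE_{W_L}(f_t)+q_{1,t}+144\sqrt{e_t}.
  \]
  Here $\cE_{W_L}(f_0)\le\varepsilon$ by Lemma~\ref{L:W}, and $\cE_{W_L}(f_t)\le q_{1,t-1}$ for $t\ge1$ by (b).
  So for every $n\le N$,
  \[
    \Phi(f_0)-\Phi(f_n)\le\varepsilon+2Q+144\delta\le209\sqrt\varepsilon,
  \]
  which is the second assertion.

  \medskip\noindent\emph{The choice of $n$.}
  Using (a) and (b) for $i=5,6,7$, together with Lemma~\ref{L:sum},
  \begin{equation}\label{eq:beta}
    \sum_{t=1}^N\beta(f_t)\le\sum_{i=5}^7\sum_{t<N}q_{i,t}\le3\cdot8\,(1+\delta)^2\le96 .
  \end{equation}
  Let $M=\sqrt N=2^{14(L-2)}$.
  For $1\le s\le N/2$ we argue in the same way for $i=2,3,4$, but only over the $M$ steps which start at $f_s$.
  This gives
  \begin{align*}
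    \sum_{t=s+1}^{s+M}\alpha(f_t)
    &\le\sum_{j=0}^28\Big(\sqrt{\cE_{B_j}(f_s)}+\sum_{t=s}^{s+M-1}\sqrt{e_t}\Big)^2\\
    &\le16\beta(f_s)+48M\sum_{t=s}^{s+M-1}e_t .
  \end{align*}
  Now sum over $s$.
  We have $s+M\le N$, and each $e_t$ occurs for at most $M$ values of $s$.
  By \eqref{eq:errors} and \eqref{eq:beta},
  \[
    \frac{NM}2\min_{1\le t\le N}\alpha(f_t)\le16\cdot96+48N\Sigma\le1584 .
  \]
  Hence some $1\le n\le N$ has $\alpha(f_n)\le2^{12}N^{-3/2}=2^{96-42L}$.
  For $L\ge19$ this is at most $2^{-35(L+1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:gap}]
  Suppose $f$ is a finitely supported unit vector with $\alpha(f)+\beta(f)+\gamma(f)<2^{-1050}=2^{-35\cdot30}$.
  Put $f^{(30)}=f$, and apply Lemma~\ref{L:phase} with $L=30,31,\dots$ in turn.
  We obtain functions $f^{(L)}$ of norm at most $1$, with $\alpha(f^{(L)})\le2^{-35L}$ and
  \begin{equation}\label{eq:mass}
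    \|f^{(L)}\|^2\ge\Phi(f^{(L)})\ge1-8\cdot2^{-1050}-209\sum_{k\ge30}(3/4)^k>\frac12 .
  \end{equation}

  Let $K$ be the set of all sections of elements of $\supp f$.
  Taking sections does not increase word length, so $K$ is finite.
  By Lemma~\ref{L:step}(e), every $f^{(L)}$ is supported in $K$.
  A subsequence therefore converges to a non-zero function $f^{(\infty)}$ supported in $K$, with $\alpha(f^{(\infty)})=0$.
  Its support is a finite non-empty subset of $G$ which is invariant under left multiplication by $\langle A_0,A_1\rangle$.
  This is impossible, as that group is infinite by Lemma~\ref{L:words}.

  If $G$ were amenable, normalized indicators of F{\o}lner sets would violate the inequality just proved.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
  Take the admissible pair of Lemma~\ref{L:binary}, and read words over $X$ as binary words with length divisible by $31$.
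  Every section of an element of $G$ permutes $X$ by an element of $A$, so $G$ embeds in $\Aut(T_2)$.
  Let $s$ be a generator, $v$ a word over $X$, and $u$ a binary word with $|u|<31$.
  The section of $s$ at $vu$ is determined by $s_v$ and $u$, and is trivial if $s_v$ is.
  So the generators have finitely many sections in $T_2$, and all of these have activity $O(n^3)$.
  They generate an automaton group of degree $3$ which contains $G$, and is therefore non-amenable.

  For $m>2$, let each state of this binary automaton fix the $m-2$ new letters and have trivial sections at them.
  This changes neither the group nor the activity.
\end{proof}

\begin{remark}
  The degree $d$ mother group of \cite{AAV1} is generated by the groups $\rho_1^k(\Sym(m))$ for $0\le k\le d+1$ and $\rho_1^k(E)$ for $0\le k\le d$, where $E$ is the group permuting the first non-zero letter of a word.
  Since $\rho_i(g)$ is an $E$-conjugate of $\rho_1(g)$, this mother group contains a copy of $G$ whenever $d\ge3$ and $m\ge2^{31}$, and is then non-amenable.
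  We do not determine which of the mother groups on smaller alphabets are amenable.
\end{remark}

\section{Two variations}\label{sec:variations}

The regular representation entered Lemma~\ref{L:step}(a)--(d) only through the two marginals.
When $H=A=\Alt(X)$ both can be avoided.

\begin{proof}[Proof of Theorem~\ref{T:relT}]
  By \eqref{eq:rho} and (A3),
  \[
    \big[\rho_i(g),\ \sigma_i\rho_i(g')\sigma_i^{-1}\big]=0*\rho_i([g,g']).
  \]
  The nine generating groups are perfect, so $0*F\le G$ for each of them other than $F=A_0$.
  For $A_0$ this follows from Lemma~\ref{L:words}.
  Hence $0*G\le G$, and so $G=G\wr A$.
  In particular $\Lambda\le G$.

  Let $f$ be a vector in a unitary representation $\pi$ of $G$.
  Repeat the construction of Lemma~\ref{L:step} inside $\pi$, with $\varphi=f$.
  Set $f^+=\chi$, regarded as a vector of the representation $\pi^+(g)=\pi(0*g)$.
  Each $F_i$ is generated by perfect groups, and is therefore perfect.
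  Thus $D_i=(i*F_i)\times(\bar i*F_i)$.
  It follows that $\chi$ is fixed by $i*F_i$, so that $\pi^+(\rho_i(g))\chi=\pi(\rho_i(g))\chi$ for $g\in F_i$.
  It also follows that $0*F_i\le D_i'$.
  These two facts replace Lemma~\ref{L:marginal} in the proofs of (a) and (b), and in (c) that lemma is not needed.
  So (a)--(d) hold, with the energies of $f^+$ computed in $\pi^+$.
  Lemma~\ref{L:phase} used only (a)--(d) and Lemma~\ref{L:W}, and it holds as well.

  Suppose now that $f$ is a unit vector with $\alpha(f)+\beta(f)+\gamma(f)<2^{-1050}$.
  Iterate as in the proof of Theorem~\ref{T:gap}, and number the vectors from all the steps consecutively as $f=f_0,f_1,\dots$.
  They lie in one Hilbert space, and $\|f_t\|^2>1/2$ for all $t$ by \eqref{eq:mass} and (d).
  In terms of $\pi$ we have
  \[
    f_{t+1}=R_tP_{0^t*H}f_t,
  \]
  where $R_t$ is the average over a finite group which contains $0^ty*A$ and acts only in the subtrees at $0^tx$ with $x\ne0$.
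  These subtrees are disjoint for different $t$, so the projections $R_t$ commute.
  By the third assertion of Lemma~\ref{L:phase},
  \[
    \|f_n-R_{n-1}\cdots R_0f\|\le\sum_{t<n}\|f_t-P_{0^t*H}f_t\|\le\sum_{L\ge30}(3/4)^L<\frac14 .
  \]
  The projections $R_{n-1}\cdots R_0$ decrease, so $R_{n-1}\cdots R_0f$ converges.
  The limit is $\Lambda$-invariant, and has norm at least $2^{-1/2}-1/4>0$.
\end{proof}

If exponential activity is allowed, a single step can reduce all the energies at once.
We use the following theorem of Kassabov \cite{Kassabov}: the groups $\Sym(m)$ have generating sets of bounded size whose Kazhdan constants are bounded away from $0$.
Every permutation is a product of at most two involutions.
Hence there are absolute constants $k$ and $c_0$ such that, for every $m\ge2$, the group $\Sym(m)$ contains involutions $s_1,\dots,s_k$ (repetitions allowed) with
\begin{equation}\label{eq:kassabov}
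  \cE_{\Sym(m)}(f)\le c_0\sum_{i=1}^k\cE_{\langle s_i\rangle}(f)
\end{equation}
for every vector $f$ in every unitary representation.

\begin{proof}[Proof of Theorem~\ref{T:contracting}]
  We take a new alphabet
  \[
    X=\{0\}\sqcup Z_1\sqcup\dots\sqcup Z_{2k}\sqcup Z_*,
  \]
  where each $Z_j$ and $Z_*$ has $n\ge2$ letters.
  Let $A=\Sym(X)$, with $s_1,\dots,s_k$ as in \eqref{eq:kassabov}.
  For $E\subset X$ write $E*g=\prod_{x\in E}(x*g)$, and define recursively
  \[
    s_{k+i}=(Z_i*s_i)(Z_{k+i}*s_{k+i}),\qquad 1\le i\le k .
  \]
  These are involutions with disjoint supports, so they generate a finite group $B$.
  Let $\Gamma=\langle A,B\rangle=\langle s_1,\dots,s_{2k}\rangle$.
  First level sections of elements of $A$ are trivial, and those of elements of $B$ lie in $A\cup B$.
  So an element of length $\ell$ with respect to $A\cup B$ has first level sections of length at most $(\ell+1)/2$.
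  Thus $\Gamma$ is a contracting automaton group.

  Fix $j\le2k$, and let $b$ be the one of $s_{k+1},\dots,s_{2k}$ whose definition contains the factor $Z_j*s_j$.
  If $\sigma\in A$ exchanges $l\le n$ letters of $Z_j$ with $l$ letters of $Z_*$ and fixes the rest, then $b\sigma b\sigma^{-1}=E*s_j$ with $|E|=2l$.
  Conjugating by $A$, we find that $E*s_j$ is a product of at most five elements of $A\cup\{b\}$ whenever $|E|$ is even and at most $2n$.
  In particular, the section at $0$ maps the stabilizer of $0$, which is a proper subgroup, onto $\Gamma$.
  So $\Gamma$ is infinite.

  Put $Y_j=Z_j\cup\{0\}$, and for $V\subset Y_j$ consider the finite subgroup
  \[
    D_j(V)=\{E*s_j:\ E\subset V,\ |E|\text{ even}\}\le\Gamma .
  \]
  For $f\in\ell^2(\Gamma)$ let $\eta(f)=\sum_{j\le2k}\cE_{\langle s_j\rangle}(f)$.
  Define $\varphi\in\ell^2(\Gamma^X)$ as in Lemma~\ref{L:step}, and set
  \[
    \psi=P_A\varphi,\qquad \chi=\prod_{j\le2k}P_{D_j(Z_j)}\,\psi .
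  \]
  Let $f^+$ be the marginal of $\chi$ under $\omega\mapsto\omega_0$.
  By \eqref{eq:kassabov}, the length bound above, (E1) and Lemma~\ref{L:marginal}, there is a constant $c_1$, independent of $n$, such that
  \[
    \|\varphi-\psi\|^2\le c_1\eta(f),\qquad \cE_{D_j(Y_j)}(\psi)\le c_1\eta(f)\quad\text{for all }j .
  \]

  Fix $j$, and for $y\in Y_j$ let $J_y=P_{D_j(Y_j\setminus\{y\})}-P_{D_j(Y_j)}$.
  Since $|Y_j|\ge3$, any two of the groups $D_j(Y_j\setminus\{y\})$ generate the abelian group $D_j(Y_j)$.
  Hence the $J_y$ and $P_{D_j(Y_j)}$ are projections with mutually orthogonal ranges.
  As $\psi$ is $A$-invariant, the norms $\|J_y\psi\|$ are equal, and so $\|J_0\psi\|^2\le c_1\eta(f)/n$.
  The group $D_j(Y_j)$ commutes with every $D_{j'}(Z_{j'})$, and the section at $0$ maps it onto $\langle s_j\rangle$.
  By Lemma~\ref{L:marginal} and (E2),
  \[
    \cE_{\langle s_j\rangle}(f^+)\le\cE_{D_j(Y_j)}(\chi)\le\cE_{D_j(Y_j)}\big(P_{D_j(Z_j)}\psi\big)=\|J_0\psi\|^2 .
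  \]
  Summing over $j$, and using (E3) for the norm, we get with $c=(2k+1)c_1$ that
  \[
    \eta(f^+)\le\frac cn\,\eta(f),\qquad 0\le\|f\|^2-\|f^+\|^2\le c\,\eta(f).
  \]

  Choose $n\ge2c$, and suppose that $f$ is a finitely supported unit vector with $\eta(f)\le1/(4c)$.
  Under iteration of $f\mapsto f^+$, the quantity $\eta$ tends to $0$, while the squared norm stays at least $1/2$.
  As in Lemma~\ref{L:step}(e), the supports stay in the finite set of sections of elements of $\supp f$.
  A subsequential limit is a non-zero, finitely supported, invariant function on the infinite group $\Gamma$, which is impossible.
  So no such $f$ exists, and $\Gamma$ is not amenable.
\end{proof}

\end{document}
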